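\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[textwidth=16cm,textheight=22cm,centering]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\A}{\mathbb A}
\newcommand{\Av}{\mathbb E}
\newcommand{\vo}{\mathfrak o}
\newcommand{\vO}{\mathcal O}
\newcommand{\vp}{\mathfrak p}
\newcommand{\vq}{\mathfrak q}
\newcommand{\vn}{\mathfrak n}
\newcommand{\vl}{\mathfrak l}
\newcommand{\vR}{\mathfrak R}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cV}{\mathcal V}
\newcommand{\cD}{\mathcal D}
\newcommand{\sV}{\mathsf V}
\newcommand{\bL}{\mathbf L}
\newcommand{\be}{\mathbf e}
\newcommand{\one}{\mathbf 1}
\newcommand{\rR}{\mathrm R}
\DeclareMathOperator{\Nr}{Nr}
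\DeclareMathOperator{\nr}{nr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\End}{End}

\title{Subconvex bounds for toric integrals by raising the level}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We bound the central value in Waldspurger's formula, for a fixed cuspidal representation of $\GL_2$ over a number field, in terms of the discriminant $D$ of the quadratic extension and the conductor $C$ of the character. With no hypothesis on split places we obtain $D^{1/2-25/512+\epsilon}C^{3/8+\epsilon}$. Given a zero-free half-plane for Hecke $L$-functions, recently announced for every number field, the saving in $D$ becomes $25/306$. Under the Ramanujan--Petersson conjecture the two savings are $1/16$ and $1/10$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

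\subsection{Toric Periods and Subconvexity}

Let $E/F$ be a quadratic extension of number fields. Waldspurger's formula \cite{Wa} relates the integral of a cusp form in $\pi$ against a character $\Omega$ of the torus $E^\times$ to the central value $L(1/2,\pi_E\otimes\Omega)$. The trivial estimate of the integral corresponds to the convexity bound. A power saving leads to the equidistribution of sparse sets of Heegner points and closed geodesics.

Two routes to such a saving are known when $E$ varies. One treats the $L$-function as a general Rankin--Selberg convolution, as Michel and Venkatesh do in \cite{MV}. The other, due to Wu \cite{Wu}, amplifies the toric integral itself. It gives a much better exponent in the conductor of $\Omega$, but it needs many small primes split in $E$. We take a third route, through the positivity of the relative trace formula.

\subsection{Statement of Main Result}

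Fix a unitary cuspidal representation $\pi$ of $\GL_2$ over $F$, with central character $\omega$. Following \cite{Wu}, call $(E,\Omega)$ \emph{admissible} if $\Omega$ is a Hecke character of $E$ restricting to $\omega^{-1}$ on the ideles of $F$, and $\varepsilon(1/2,\pi_E\otimes\Omega)=1$. Let $D$ be the norm of the discriminant of $E/F$, and $C$ the analytic conductor of $\Omega$ (without the discriminant). Let $\theta\le 7/64$ be a bound towards the Ramanujan--Petersson conjecture for $\GL_2$ over $F$ at all places. The value $7/64$ is allowed by \cite{BB}.

\begin{definition}
The field $F$ has property \textup{(ZF)} if, for some $\sigma_0<1$, no $L$-function of a finite order Hecke character of $F$ vanishes in $\Re s>\sigma_0$.
\end{definition}

\begin{theorem}\label{Main}
Let $(E,\Omega)$ be admissible and $\epsilon>0$.
\begin{itemize}
\item[(1)] With no further hypothesis,
$$L(1/2,\pi_E\otimes\Omega)\ll_{F,\pi,\epsilon}D^{\frac12-\frac{1-2\theta}{16}+\epsilon}\,C^{\frac38+\epsilon}.$$
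\item[(2)] If $F$ has property \textup{(ZF)}, then for some $A$ depending only on $F$,
$$L(1/2,\pi_E\otimes\Omega)\ll_{F,\pi,\epsilon}D^{\frac12-\frac{1-2\theta}{10-4\theta}+\epsilon}\,C^{A}.$$
\end{itemize}
\end{theorem}

\begin{remark}
(1) Property (ZF) for $\mathbb Q$, with $\sigma_0=7/8$, is part of the main theorem of \cite{Op}. It has since been announced for all number fields: see \cite{Liu}, and the result of Cureton and Thorner quoted in \cite{FSW}. Granting these preprints, part (2) is unconditional too. We use (ZF) only in \S\ref{Split}, to produce split primes.

(2) We do not reach the Burgess exponent $D^{3/8}$. Even for $\theta=0$ the method stops at $D^{2/5}$. Also, unlike \cite{Wu}, we do not track the dependence on $F$ and $\pi$.
\end{remark}

Here is the idea, for $F=\mathbb Q$ and a class group character $\chi$. Let $\lambda_\chi$ denote the coefficients of $L(s,\chi)$. By positivity the central value is at most its sum over the forms of an auxiliary level $\ell$. The relative trace formula evaluates this sum as roughly
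$$\ell+\frac{\ell}{\sqrt D}\sum_{k\ll D/\ell}\lambda_1(k)\lambda_\chi(D-\ell k).$$
We average over $\ell\asymp L$ and remove $\lambda_1(k)$ by Cauchy--Schwarz. The correlation of $\lambda_\chi(D-\ell_1k)$ with $\lambda_\chi(D-\ell_2k)$ is the geometric side of a second relative trace formula. That formula has level $\ell_1\ell_2$ and contains the Hecke operator of index $\ell_1-\ell_2$, whose spectral gap gives the saving. Squares are always allowed as levels, and they give the exponent of $D$ in (1). With split primes as levels, the second formula can be estimated by the same argument as the first, and iteration gives (2).

Averaging over an auxiliary level by positivity is Iwaniec's idea \cite{Iw}. The trace formula is Jacquet's \cite{Ja}. It was used in \cite{MR,FW,HN} for subconvexity when the level of $\pi$ also grows. Lemma \ref{Reduction}(2) is a form of Linnik's basic lemma (see \cite{ELMV}), and estimates of a kernel by two such counts appear in \cite{GM}. For large $C$ we follow the strategy of Bykovskii \cite{By,BH,Y1}, with test functions in the spirit of \cite{NV}.

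We now compare with earlier bounds. For $\theta=7/64$ our savings in $D$ are $25/512=0.0488\ldots$ and $25/306=0.0816\ldots$. The Rankin--Selberg route gives $(DC)^{1/2-1/64+\epsilon}$ by Humphries and Yang \cite{HY}, improved to $(DC)^{1/2-1/60+\epsilon}$ by Yang \cite[Theorem C]{Y2}. Under its hypothesis on split primes, the main theorem of \cite{Wu} saves $\delta/(4+2B)$ in $D$ and at most $(1-2\theta)/(8+4B)$ in $C$. There $B>0$, and $\delta$ is the saving for quadratic twists. Even $B=0$ and the Weyl value $\delta=1/6$ would give only $1/24$ and $(1-2\theta)/8$, so part (1) is stronger in both aspects. For fixed $E$ the exponent $3/8$ is that of \cite{Y1}.

\subsection{Notations and Conventions}

We write $d$, $\vo$, $\A$, $\psi$ for the degree, integers, adeles and standard additive character of $F$. The module of $F_v$ is $|\cdot|_v$, the residue cardinality is $q_v$, and $\Nr$ is the absolute norm. For $E/F$ we write $\vO$, $N$, $\eta$ for the integers, the norm and the quadratic character. The local factor of $D$ is $D_v$, and $\vO_v^\vee$ is the inverse different of $E_v/F_v$. For $v\mid\infty$ we put $D_v=1$ and let $\vO_v=\vO_v^\vee$ be the unit ball. Averages are denoted by $\Av$. Put
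$$\bL=L(1/2,\pi_E\otimes\Omega),\qquad \kappa=1-2\theta,\qquad Q=2DC.$$
The notation $X\preceq Y$ means $X\ll_{F,\pi,\epsilon}Q^\epsilon Y$ for all $\epsilon>0$, and $X\approx Y$ means $X\preceq Y\preceq X$. All parameters below lie between $Q^{-O(1)}$ and $Q^{O(1)}$.

Fix a finite set $S_0$ of places such that the ring of $S_0$-integers is principal. We require it to contain the infinite places, the divisors of $2$ and of the different of $F$, and the places where $\pi$ ramifies. Let $S_1$ be $S_0$ together with the places where $\Omega$ ramifies. Let $S_2$ be the set of remaining places ramified in $E$. Put $S=S_1\sqcup S_2$ and $|y|_S=\prod_{v\in S}|y|_v$. Local constants are uniform in $v$, so a product of local estimates over $S$ loses only $O(1)^{|S|}\preceq1$.

For $v\in S_1$ choose $\rho_v\in F_v^\times$, positive if $v\mid\infty$, as follows. If $v\notin S_0$, then $\Omega_v$ is trivial on $\vo_v^\times$, so its conductor $C(\Omega_v)$ is an even power of $q_v$. We take $|\rho_v|_v=C(\Omega_v)^{-1/2}$. If $v\in S_0$, we take $|\rho_v|_v\asymp C(\Omega_v)^{-1/2}$ with sufficiently small constants depending on $F$ and $\pi$. Thus $\Omega_v$ is trivial on $1+\rho_v\vO_v$ for finite $v\in S_1$. Put
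$$c_v=|\rho_v|_v^{-1},\qquad c=\prod_{v\in S_1}c_v\asymp C^{1/2},\qquad D_1=\prod_{v\in S_1}D_v\ll c.$$

At an infinite place, a \emph{bump of width $s$} is a function supported in a ball of radius $O(s)$ whose $k$-th derivatives are $O(s^{-k})$, for $k$ up to a large constant depending on $F$. It is \emph{smooth} if this holds for all $k$. At a finite place, a bump of width $s$ at $a\in E_v$ is a bounded multiple of $\one_{a+s\vO_v}$.

Additive measures are self-dual. On $T=E^\times/F^\times$ we give the image of $\vO_v^\times$ volume $1$, and use fixed measures at infinity. Then $[T]=T(F)\backslash T(\A)$ has volume $V\asymp D^{1/2}L(1,\eta)\preceq D^{1/2}$.

\section{Miscellaneous Preliminaries}

\subsection{Points in Boxes}

A \emph{box} of volume $X=\prod X_v$ is a set $\{y\in\A:|y|_v\le X_v\}$, where $X_v\in|F_v^\times|_v$ is almost always $1$. Let $\Xi=\bigoplus_{v\notin S_1}F_v/\vo_v$. For $\xi\in\Xi$ let $\vq_\xi$ be its denominator and $H(\xi)=\Nr\vq_\xi$. For $y$ integral outside $S_1$ put $\psi(\xi y)=\prod_{v\notin S_1}\psi_v(\xi_vy)$.

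\begin{lemma}\label{Box}
Let $y$ run over the elements of $F$ in a box of volume $X$.
\begin{itemize}
\item[(1)] There are $O(X)$ non-zero $y$, and none if $X<1$. A translate of the box contains $O(1+X)$ elements of $F$.
\item[(2)] For $0\le s\le1$ we have $\sum_{y\ne0}\prod_{v\in S}(X_v/|y|_v)^s\preceq X$.
\item[(3)] If $X_v=1$ for $v\notin S_1$, then $\sum_{H(\xi)\le Z}|\sum_yb_y\psi(\xi y)|^2\ll(X+Z^2)\sum_y|b_y|^2$.
\end{itemize}
\end{lemma}

\begin{proof}
(1) is standard.

(2) The numbers $X_v/|y|_v$ for $v\notin S$ define an integral ideal $\mathfrak a$, and the summand is $(X/\Nr\mathfrak a)^s$. Given $\mathfrak a$, there are $\preceq1$ choices for the valuations of $y$ in $S$, by Rankin's trick. Then there are $\preceq1$ choices for $y$, by the unit theorem. Now sum over $\Nr\mathfrak a\le X$.

(3) Enlarge the box at infinity so that $X/Z^2$ is large. Majorize it by a non-negative function of integral $O(X)$ whose Fourier transform is supported in a box of volume $O(1/X)$. By Poisson summation and (1), the characters are orthogonal for this weight. Apply Bessel's inequality.
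\end{proof}

\subsection{Norm Fibres and a Summation Formula}

The map $t\mapsto t/\bar t$ carries the measure of $T_v$ to the norm one group, and hence to every fibre $N\alpha=m\neq0$. For a function $\varphi$ on $E_v$ put $W_\varphi(m)=\int_{N\alpha=m}\varphi(\alpha)$. Then
$$\int_{E_v}\varphi=\varsigma_v\int_{F_v}W_\varphi,\qquad \varsigma_v\asymp D_v^{-1/2},\qquad \varsigma_v=L(1,\eta_v)^{-1}\quad(v\notin S).$$
The fibre meets $s\vO_v^\vee$ only if $|m|_v\ll D_v|s|_v^2$, and then in volume $\ll(D_v|s|_v^2/|m|_v)^\epsilon$. For $v\notin S$, $W_{\one_{\vO_v}}(m)$ is the number of ideals of $\vO_v$ of norm $m\vo_v$. We call these facts the \emph{divisor bound}.

For $\varphi=\otimes\varphi_v$ on $\A_E$ put $W_\varphi=\prod W_{\varphi_v}$ and
$$\cD(\varphi)=\sum_{m\in F^\times}W_\varphi(m)-V\int_{\A_E}\varphi .$$
This linear form is unchanged by $\varphi\mapsto\varphi(z\,\cdot)$ when $z$ is an idele with $Nz\in F^\times$.

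For $v\notin S_1$ and $\xi_v\neq0$, the Gauss sum $\gamma_v(\xi_v)=\int_{\vO_v}\psi_v(-\xi_vN\alpha)\,d\alpha$ has modulus $|\xi_v|_v^{-1}$. Put $\gamma_v(0)=1$ and $\gamma=\prod\gamma_v$, so that $|\gamma(\xi)|=1/H(\xi)$.

\begin{lemma}\label{Voronoi}
Let $0<t\le1$. For $\xi\in\Xi$ let $\varphi^\xi=\otimes\varphi_v^\xi$, where for $v\notin S_1$
$$\varphi^\xi_v(\alpha)=D_v^{1/2}\one_{\vO_v}(\alpha)\psi_v(\xi_vN\alpha)\quad(\xi_v\ne0),\qquad\varphi_v^\xi=\one_{\vO_v^\vee}\quad(\xi_v=0).$$
Suppose that $\varphi_v^\xi$ for finite $v\in S_1$, and $\varphi_v^\xi(t\,\cdot)$ for $v\mid\infty$, are bumps of width $\rho_v$ at $0$ or $1$, uniformly in $\xi$. Then
$$\sum_{H(\xi)\le Z}|\cD(\varphi^\xi)|^2\preceq c^{O(1)}DZ^2.$$
\end{lemma}

\begin{proof}
Average Poisson's formula for $E$ over the norm one torus and use Hasse's norm theorem. This gives $\cD(\varphi)=\sum_{m\ne0}W_{\hat\varphi}(m)-V\varphi(0)$. The terms $V\varphi^\xi(0)$ contribute
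$$\preceq D\sum_{\Nr\vq\le Z}\Nr\vq\prod_{v\mid\vq}D_v\preceq DZ^2.$$

For the rest we may assume $H(\xi)\asymp Z$. Outside $S_1$, the transform $\hat\varphi_v^\xi$ is $D_v^{1/2}\one_{\vO_v}$ if $\xi_v=0$. Otherwise, by completing the square, it is
$$D_v^{1/2}\,\overline{\gamma_v(\xi_v)}\,\one_{\xi_v\vO_v}(\alpha)\,\psi_v(-N\alpha/\xi_v).$$
For each denominator choose a generator $q$ outside $S_0$, with $|q|_v\asymp1$ at finite $v\in S_0$ and $|q|_v\asymp|Z^{1/d}|_v$ at infinity. Put $m=k/q^2$, and $\xi^*_v=1/(q^2\xi_v)$ for $v\mid\vq_\xi$. The map $\xi\mapsto\xi^*$ permutes the elements with a given denominator, and
$$\sum_mW_{\hat\varphi^\xi}(m)\ll\frac{D^{1/2}t^{2d}}Z\Big|\sum_{k\ne0}\psi(-\xi^*k)\,W_{f_\xi}(k/Y)\prod_{v\notin S_1}W_{\one_{\vO_v}}(k)\Big|.$$
Here $Y=Z^{2/d}t^{-2}$ is embedded at infinity, and $f_\xi$ is a function on $\prod_{v\in S_1}E_v$. Its support and level at the finite places, and its Schwartz seminorms up to a large order, are $O(c^{O(1)})$.

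To remove the dependence on $\xi$, expand $f_\xi$ in products of characteristic functions of cosets and Hermite functions. This costs $c^{O(1)}$. Up to decaying tails, $k$ then lies in a box of volume $c^{O(1)}Z^2t^{-2d}\ge Z^2$. Lemma \ref{Box}(3) and the divisor bound give $c^{O(1)}Dt^{4d}Z^{-2}(Z^2t^{-2d})^2$, as required.
\end{proof}

\subsection{Relative Trace Formula}

Let $B=E+Ej$ be either the quaternion algebra attached to $(\pi,E,\Omega)$ by the theorem of Tunnell and Saito (see \cite[\S2.1]{Wu}), or $B'=\End_F(E)$ with $j$ the conjugation. It is split outside $S_0$. At each place rescale $j$ by $E_v^\times$ so that $\iota_v=j^2$ is $1$ if $B_v$ is split, and belongs to a fixed finite set of integers otherwise. At finite split places put
$$\vR_v=\End(\vO_v)=\{\alpha+\beta j:\ \alpha,\beta\in\vO_v^\vee,\ \alpha+\beta\in\vO_v\}.$$
At the other places put $\vR_v=\vO_v+\vO_vj$. On $G=B^\times/F^\times$ we give the image of $K_v=\vR_v^\times$ volume $1$, and use fixed measures at infinity. For $v\in S_1$ let $K_v(\rho)$ be $1+\rho_v\vR_v$, or the ball of radius $\rho_v$ about $1$ if $v\mid\infty$.

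For a Hecke character $\chi$ of $E$ put $P_\chi(f)=\int_{[T]}f\chi$ and $\chi^\natural(t)=\chi(t/\bar t)$. We have $\chi^\natural=1$ exactly when $\chi$ factors through $N$. Let $\phi=\otimes\phi_v$ be continuous and compactly supported modulo the centre, with the central character that makes the following integrand well defined:
$$I(\phi;\chi_1,\chi_2)=\iint_{[T]^2}\sum_{g\in G(F)}\phi(t_1^{-1}gt_2)\,\chi_1(t_1)\overline{\chi_2(t_2)}\,dt_1dt_2.$$
If $\rR$ is the right regular representation, then
\begin{equation}\label{Pos}
I(h*h^*;\chi,\chi)=\|P_\chi\circ\rR(h)\|^2 .
\end{equation}
We write $I_1$ for the contribution to $I$ of the one dimensional representations, and $L^2_0$ for their orthogonal complement.

For $g=\alpha+\beta j$ put $x(g)=-j^2N\beta/\nr(g)$, so that $1-x(g)=N\alpha/\nr(g)$. We need two cases:
\begin{itemize}
\item[(a)] $\chi_1=\chi_2=\chi$, where we put $\Upsilon(g)=\overline{\chi(\alpha)}$;
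\item[(b)] $B=B'$, $\chi_1=1$ and $\chi_2=\chi^\natural$, where we put $\Upsilon(g)=\chi(\beta/\alpha)$.
\end{itemize}
In both, $\chi_1(t_1)\overline{\chi_2(t_2)}=\Upsilon(t_1^{-1}gt_2)$ for rational $g$ with $x(g)\ne0,1$. Such $g$ have trivial stabilizer in $T\times T$. Their double cosets are determined by $x$ (Hilbert 90), and a value of $x$ occurs if it occurs everywhere locally (Hasse). Unfolding gives
\begin{equation}\label{RTF}
I=I_{\rm sing}+\sum_{x\in F\setminus\{0,1\}}\prod_vO_v(x),\qquad|I_{\rm sing}|\le V\int_{T(\A)}\big(|\phi(t)|+|\phi(tj)|\big)\,dt,
\end{equation}
\begin{equation}\label{Orb}
O_v(x)=\frac{|2|_v}2\sum_{\nu\in F_v^\times/F_v^{\times2}}\int_{N\alpha=\nu(1-x)}\int_{\iota_vN\beta=-\nu x}(\phi_v\Upsilon_v)(\alpha+\beta j).
\end{equation}
Indeed, the products of fibres in \eqref{Orb} cover the orbit twice. Multiplying $(\alpha,\beta)$ by norm one elements $(a,b)$ amounts to the action of $(ab,a/b)$, a substitution of Jacobian $|2|_v$.

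\begin{lemma}\label{OneDim}
Let $B=B'$ and $\chi=1$. The integral of $\phi_v$ for the local Tamagawa measure is $|2|_v^{-1}\varsigma_v^2\int O_v(x)\,dx$, and this measure gives $K_v$ volume $\asymp1$. If $\eta\circ\det=1$ on the support of $\phi$, then
$$I_1(\phi;1,1)=V^2\prod_v\varsigma_v^2\int_{F_v}O_v(x)\,dx .$$
\end{lemma}

\begin{proof}
On $\{\det=\nu\}$ the Tamagawa measure is $|\nu|_v^{-1}d\alpha\,d\beta/d\det$. This is $\varsigma_v^2\,dx$ times the two fibre measures. For finite $v$ the order $\vR_v$ has additive volume $\asymp1$. Finally, only $1$ and $\eta\circ\det$ have a non-zero period, and the Tamagawa number of $\mathrm{PGL}_2$ is $2$.
\end{proof}

\subsection{Waldspurger Formula}

We also write $\pi$ for the Jacquet--Langlands transfer to $B^\times$. Locally there is a non-zero functional $P_v$ with
$$\int_{T_v}\langle\pi_v(t)f,f'\rangle\,\Omega_v(t)\,dt=P_v(f)\overline{P_v(f')}.$$
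Let $f=\otimes f_v\in\pi$ have unit spherical components outside $S$. With our measures, Waldspurger's formula (\cite{Wa}, \cite[Theorem 1.4]{YZZ}) gives
\begin{equation}\label{Wald}
|P_\Omega(f)|^2\approx D^{1/2}\,\bL\prod_{v\in S}|P_v(f_v)|^2 .
\end{equation}

\section{Local Estimations}

We often drop the index $v$ in the proofs of this section.

\subsection{Test Vectors}

\begin{lemma}\label{Vector}
For $v\in S$ there is a unit vector $f_v\in\pi_v$ with $|P_v(f_v)|\gg1$ and the following property. It is spherical if $v\in S_2$, and fixed by $K_v(\rho)$ if $v\in S_1$ is finite. If $v\mid\infty$, its derivatives of order $k$ have norm $O(\rho_v^{-k})$.
\end{lemma}

\begin{proof}
For $v\in S_2$, Macdonald's formula gives
$$|P(f)|^2\ge1-\frac{q^\theta+q^{-\theta}}{q^{1/2}+q^{-1/2}}\gg1.$$
From now on let $v\in S_1$.

\emph{$E_v$ split.} In the Kirillov model (for an unramified additive character if $v$ is finite), $P(f)$ is a constant times $\int f(y)\tau(y)\,d^\times y$. Here $\tau$ is a component of $\Omega_v$. Take $f(y)=\tau^{-1}(y)f_0(\rho y)$, where $f_0$ is $\one_{\vo^\times}$ or a fixed non-negative smooth function supported near $1$. Then $|P(f)|\asymp1$.

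At infinity the Lie algebra acts by multiples of $y$ and $y\partial_y$, and by $y^{-1}$ times a quadratic polynomial in $y\partial_y$, together with their conjugates. This gives the bounds on derivatives.

At a finite place let $|\rho|=q^{-n}$. The upper triangular part of $K(\rho)$ clearly fixes $f$. By the local functional equation, the Weyl translate of $f$ is supported in $|y|\le q^{a+b-n}$. Here $a$ is the conductor exponent of $\pi_v\otimes\tau$ and $b$ is the degree of its $L$-factor. For $v\notin S_0$ we have $a=2n$ and $b=0$. For $v\in S_0$ we have $a+b\le2n$ by the choice of $\rho$. So the lower unipotent part of $K(\rho)$ also fixes $f$.

\emph{$E_v$ a field.} Now $P=\langle\cdot,\hat f\rangle$ for a $T_v$-eigenvector $\hat f$ of norm $\asymp1$. We take $f$ proportional to $\hat f$ at infinity, and to its projection on the $K(\rho)$-fixed vectors otherwise. If $B_v$ is a division algebra, then $\pi_v$ is finite dimensional and the claim is clear. At any other real place, $\hat f$ has weight $O(1/\rho)$, which suffices.

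Let $v\in S_0$ be finite with $B_v$ split. By \cite[Theorem 1]{Ca}, for $n$ beyond the conductor exponent of $\pi_v$, the $K$-module $\pi_v/\pi_v^{K(\rho)}$ depends only on $\omega_v|_{\vo^\times}$. So it is the corresponding quotient of a space of functions on the primitive vectors of the lattice $\vO$. These vectors are units or uniformizers, and $\Omega$ is trivial on $1+\rho\vp^{-1}\vO$. Hence every function in that space transforming under $\vO^\times$ like $\hat f$ is fixed by $K(\rho)$. The quotient has no such eigenvector, so $\hat f$ is fixed by $K(\rho)$.

Let $v\notin S_0$. Realize $\pi_v$ on homogeneous functions on $E_v\setminus\{0\}$. Let $f'$ be supported on $F_v^\times\vO^\times$ and equal to $\Omega$ on $\vO^\times$. It is fixed by $K(\rho)$, so it suffices to show $|P(f')|=\|f'\|$. This is clear if $v$ is inert. If $v$ ramifies, then $K(\rho)z=z(1+\rho z^{-1}\vO)$ for a uniformizer $z$, and $\Omega$ is non-trivial on $1+\rho z^{-1}\vO$. So $\pi(z)f'$ has average zero over $K(\rho)$ and is orthogonal to $f'$. The claim follows.
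\end{proof}

\subsection{Test Functions of Small Support}\label{Small}

Call a Hecke character $\chi$ of $E$ \emph{adapted} if it is unramified outside $S_1$, is trivial on $1+\rho_v\vO_v$ for finite $v\in S_1$, and has $k$-th derivatives $O(\rho_v^{-k})$ near $1$ at infinity. Then $\Omega$ is adapted, and $\chi^\natural$ is adapted whenever $\chi$ is. The data $S$, $c$, $Q$ always refer to $\Omega$. Put
$$\lambda_\chi(m)=\prod_{v\notin S_1}\lambda_{\chi,v}(m),\qquad\lambda_{\chi,v}(m)=\int_{N\alpha=m,\ \alpha\in\vO_v^\vee}\overline{\chi_v(\alpha)}.$$

An \emph{auxiliary level} is an $\ell\in\vo$, prime to $S$ and with at most two distinct prime factors, of the form $\ell=Nz$ for an integral idele $z$ of $E$ with $z_v\in F_v$ for $v\in S$. A \emph{scale} is one of the two families $\sigma=\rho$ and $\sigma=\rho^2/2$. We put $r=\prod_{v\in S_1}|\sigma_v|_v^{-1}$, which is $c$ or $c^2$. For finite $v$ define
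$$\cK_v=\begin{cases}\{g\in1+\sigma_v(\vO_v+\vO_vj):\nr g=1\}&v\in S_1,\\ \{g\in\vR_v:\nr g=1\}&v\in S_2,\\ (\vO_v+z_v\vO_vj)^\times&v\notin S.\end{cases}$$
Let $\phi_v$ be the idempotent of $\cK_v$. For $v\mid\ell$ we rescale it by a factor $\asymp1$ so that $\phi_v(1)=|\ell|_v^{-1}$.

At infinity we use the first step of \cite{DM}. For a large $m$, write the Dirac mass on $\mathbb R$ as $u_0+u_1^{(m)}$ with $u_i\in C_c^{m-2}$. Rescale by $\sigma_v$, and apply this identity successively along the one-parameter subgroups of a basis of the Lie algebra. For every smooth vector $e$ we get a finite decomposition
\begin{equation}\label{DMal}
e=\sum_i\rR(h_i)\,\partial_ie .
\end{equation}
Here $|\sigma_v|_v^3h_i$ is a bump of width $\sigma_v$ at $1$, and $\partial_i$ is $\sigma_v^k$ times a monomial of degree $k$ in the basis. Put $\phi_v=\sum_ih_i*h_i^*$, and $\phi_\ell=\otimes\phi_v$.

\begin{lemma}\label{SmallOrb}
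Let $\chi$ be adapted. In case \textup{(a)} the function $\phi_\ell$ has $I_{\rm sing}\preceq D^{1/2}D_1r^2\Nr\ell$ and
$$\prod_vO_v(x)=W_{\varphi_\ell}(-x/\iota)\,\lambda_\chi(1-x).$$
Here $\varphi_{\ell,v}=|\ell|_v^{-1}\one_{z_v\vO_v}$ for $v\notin S$, and $\varphi_{\ell,v}=\frac12(\one_{\vO_v^\vee}+\one_{\vO_v})$ for $v\in S_2$. For $v\in S_1$, $\varphi_{\ell,v}$ is independent of $\ell$ and is $D_v|\sigma_v|_v^{-2}$ times a bump of width $\sigma_v$ at $0$.
\end{lemma}

\begin{proof}
We apply \eqref{Orb}. For $v\notin S$ the two unit classes $\nu$ contribute equally, and the integrand is a product. For $v\in S$ only $\nu=1$ contributes.

Let $v\in S_2$. The condition $\alpha+\beta\in\vO$ is automatic if $|x|\le1$. If $|x|=q$, then $N\alpha-N\beta\in\vo$ forces $\alpha\equiv\pm\beta$ modulo $\vO$, so the condition holds for half of the $\beta$.

Let $v\in S_1$. Then $\phi_v\ll D_v|\sigma|^{-3}$, and $\alpha$ runs over an arc of volume $\asymp|\sigma|$ near $1$. Define $\varphi_{\ell,v}(\beta)$ to be $|2|_v$ times the integral over this arc of the fibre $N\alpha=1+\iota N\beta$. At a finite place it is constant on $\sigma\vO$, because $N(1+\sigma\vO)=1+\sigma\Tr\vO\supset1+\sigma^2\vo$. The same arc bounds the integral over $T_v$, and $\phi_v$ vanishes on $T_vj$.
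\end{proof}

\subsection{Test Functions of Small Norm}

These are used only when $C$ is large. For a function $\phi$ on $B_v^\times$ put $\phi^\sharp(g)=\sup_{gK_v(\rho)}|\phi|$.

\begin{lemma}\label{Norm}
For $v\in S_1$ there is a uniformly convergent sum $\phi_v=\sum_ih_i*h_i^*$ such that
$$\sum_i\|P_v\circ\pi_v(h_i)\|^2=1,\qquad\phi_v\ll c_v^{1+\epsilon},\qquad\int_{G_v}(\phi_v^\sharp)^2\ll c_v^{1+\epsilon}.$$
Modulo the centre, the $h_i$ are supported in $K_v$, or in a fixed compact set if $v\mid\infty$.
\end{lemma}

\begin{proof}
Let $p$ be $\one_{K}$, or a fixed smooth compactly supported probability density on $G_v$. Let $f$ be the vector constructed in Lemma \ref{Vector}, and $(e_i)$ an orthonormal basis adapted to the $K$-types. Put $h_i(g)=p(g)\langle f,ge_i\rangle$. Then
$$\phi_0(g):=\sum_ih_i*h_i^*(g)=(p*p^*)(g)\,\langle f,gf\rangle .$$
Put $J=\sum\|P\circ\pi(h_i)\|^2$.

Let $\Pi$ be the projector on the $K(\rho)$-fixed vectors, or on the $K$-types of parameter at most a large multiple of $\rho^{-1-\epsilon}$. It has rank $O(c_v^{1+\epsilon})$, and
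$$\sum_{\Pi e_i=e_i}P(\pi(h_i)e_i)=\int p(g)\,P(g\Pi g^{-1}f)\,dg .$$
At a finite place this equals $P(f)$. At infinity it is within $|P(f)|/2$ of $P(f)$, by the bounds on the derivatives of $f$ and because $P$ is bounded by a fixed Sobolev norm. By Cauchy--Schwarz, $J\gg c_v^{-1-\epsilon}$.

Next, $\|\phi_0\|_2^2\ll c_v^\epsilon J$. If $E_v$ is a field, this follows from
$$J=\langle\pi(\phi_0)\hat f,\hat f\rangle=|P(f)|^2\int(p*p^*)(g)\,|\langle gf,f\rangle|^2dg.$$
If $E_v$ is split, apply Plancherel's formula on the upper unipotent group $\{n(x)\}$ in the Kirillov model. Uniformly in $g$,
$$\int_{F_v}|\langle n(x)gf,f\rangle|^2dx\ll\sup_y|f(y)|^2/|y|\ll c_v^{-1},$$
whence $\|\phi_0\|_2^2\ll c_v^{-1}$.

Take $\phi_v=\phi_0/J$, so that $\|\phi_v\|_2^2\ll c_v^{1+\epsilon}$. At a finite place $\phi_v^\sharp=|\phi_v|$. At infinity the $k$-th derivatives of $\phi_v$ are $O(c_v^{1+\epsilon}\rho^{-k})$ for all $k$. By interpolation their $L^2$-norms are $O(c_v^{1/2+\epsilon}\rho^{-k})$. Sobolev's inequality on balls of radius $\rho$ now bounds $\phi_v^\sharp$.
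\end{proof}

\begin{lemma}\label{NormOrb}
For this $\phi_v$, in case \textup{(a)}, $O_v(x)$ vanishes unless $|x|_v\ll D_v$. With $\Theta_v(x)=D_v|x(1-x)|_v^{-1/2}$ we have
$$|O_v(x)|^2\ll c_v\,\Theta_v(x)^{1+\epsilon}\int_{|x(g)-x|_v\ll D_v/c_v}\phi_v^\sharp(g)^2\,dg .$$
\end{lemma}

\begin{proof}
The orbit meets the support only if $|x|\ll D_v$, and then in volume $O(\Theta^\epsilon)$. Apply Cauchy--Schwarz, and bound $|\phi(g')|^2$ by $O(c_v^3)\int_{g'K(\rho)}(\phi^\sharp)^2$. On $g'K(\rho)$ the invariant $x$ varies by $O(D_v/c_v)$. It remains to show that the orbit meets each set $gK(\rho)$ in volume $O(c_v^{-2}\Theta)$.

Two points of this intersection with the same reduced norm differ, up to sign, by an element of $O(\rho)\vR$. If $v\in S_0$ or $D_v=1$, a ball of radius $O(|\rho|)$ meets the fibre $N\alpha=m$ in volume $O(|\rho||m|^{-1/2})$. This suffices.

Otherwise write $|m|=q^{1-k}$. The norm one elements congruent to $1$ modulo the $i$-th power of the maximal ideal have volume $O(q^{-\lfloor i/2\rfloor})$. So a coset of $\rho\vO^\vee$ meets the fibre in volume $O(|\rho|q^{\lceil k/2\rceil})$, and a coset of $\rho\vO$ meets it in volume $O(|\rho|q^{\lfloor k/2\rfloor})$. Either one of $\alpha,\beta$ lies in a coset of $\rho\vO^\vee$, and it determines the other modulo $\rho\vO$. Let $k,k'$ belong to $x,1-x$. The better of the two choices gives $O(|\rho|^2q^{(k+k')/2})$, as required.
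\end{proof}

\section{Proof of Main Theorem}

\subsection{Reduction to a Variance}

Suppose first that $\Omega=\tau\circ N$. Then $\bL=L(1/2,\pi\otimes\tau)L(1/2,\pi\otimes\tau\eta)$. The bound $L(1/2,\pi\otimes\tau)\ll C(\tau)^{3/8+\epsilon}$ of \cite[Theorem A]{Y1} gives $\bL\preceq(DC)^{3/8}$, which is enough. So we assume $\Omega^\natural\neq1$.

For adapted $\chi$ and a scale $\sigma$ define the \emph{variance}
$$\cV_\sigma(\chi,\ell)=D^{-1}\big(I(\phi_\ell;\chi,\chi)-I_1(\phi_\ell;\chi,\chi)\big).$$
We form it on the Tunnell--Saito algebra for the original character $\Omega$, and on $B'$ for all characters that arise later. Extend the functions $h_i$ of \eqref{DMal} by the idempotents of the $\cK_v$. By \eqref{Pos},
\begin{equation}\label{VarNorm}
D\,\cV_\sigma(\chi,\ell)\asymp\sum_i\|P_\chi\circ\rR(h_i)\|^2_{L^2_0}.
\end{equation}
The variance does not depend on the choice of $z$, since different choices give groups conjugate under $T(\A)$.

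\begin{lemma}\label{Reduction}
For every auxiliary level $\ell$:
\begin{itemize}
\item[(1)] $\bL\preceq D^{1/2}\,\cV_\rho(\Omega,\ell)$;
\item[(2)] $\cV_\sigma(\chi,\ell)\preceq1+D_1r^2\Nr\ell/D^{1/2}$;
\item[(3)] $\bL\preceq D^{1/2}+c^2$.
\end{itemize}
\end{lemma}

\begin{proof}
(1) Apply \eqref{DMal} to the vector $f=\otimes f_v$ of Lemma \ref{Vector}. It is fixed by the $\cK_v$, and $\|\partial_if\|\ll1$. Now use \eqref{Wald} and \eqref{VarNorm}.

(2) We have $I_1\ge0$. In Lemma \ref{SmallOrb}, $x$ lies in a box of volume $\preceq D/(D_1r^2\Nr\ell)$. Each term is $\preceq D_1r^2\Nr\ell$ by the divisor bound.

(3) Repeat (1) and (2) with $\ell=1$, using at finite $v\in S_1$ the norm one subgroup of $K_v(\rho)$. Its idempotent is $O(c_v^3)$. On this group $\beta\in\rho_v\vO_v^\vee$, and given $\beta$, the unit $\alpha$ lies on an arc of volume $O(1/c_v)$. So $I_{\rm sing}\preceq D^{1/2}c^2$, and there are $\preceq D/c^2$ other terms, each $\preceq c^2$.
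\end{proof}

\subsection{Amplification by the Level}\label{Amp}

Let $\cL$ be a set of pairwise coprime auxiliary levels, each generating a prime ideal or its square. Suppose $L<\Nr\ell\le4L$ and $|\ell|_v\asymp|L^{1/d}|_v$ at infinity. Let $\cL'=\{1\}$, or $\cL'=\cL$ provided that $|\cL|\approx L$.

Let $\varphi_{\ell\ell'}$ be as in Lemma \ref{SmallOrb}, at scale $\rho$. We substitute $x=\ell y$ and $\beta\mapsto z\beta$, where $Nz=\ell$. At the finite places this turns $\varphi_{\ell\ell'}$ into $\Nr\ell\cdot\varphi_{\ell'}$. At infinity $z_vL^{-1/(2d)}$ stays in a compact subset of $F_v^\times$, and we expand $\varphi_{\ell\ell',v}(z_v\beta)$ in a Fourier series in this variable. So for any function $\lambda$,
\begin{equation}\label{Sum}
\Av_{\ell\in\cL}\,\Av_{\ell'\in\cL'}\sum_{x\ne0}W_{\varphi_{\ell\ell'}}(-x/\iota)\,\lambda(1-x)
\end{equation}
is a linear combination, with coefficients of bounded absolute sum, of bilinear forms
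\begin{equation}\label{Bil}
\sum_{y\ne0}b(y)\,\Av_{\ell}\,a_\ell\lambda(1-\ell y),\qquad|a_\ell|\le1,\qquad b(y)=L\,\Av_{\ell'}W_{\varphi'_{\ell'}}(-y/\iota).
\end{equation}
Here $\varphi'_{\ell'}$ agrees with $\varphi_{\ell'}$ at the finite places. At infinity it is $c_v^2$ times a bump of width $\rho_vL^{-1/(2d)}$ at $0$.

The function $b$ is supported in a box of volume $\preceq D/(D_1c^2L)$. Each $y\neq0$ in it is divisible by $\preceq1$ elements of $\cL'$, so $b(y)\preceq D_1c^2L$. Hence
\begin{equation}\label{bNorm}
\sum_{y\ne0}|b(y)|^2\preceq DD_1c^2L.
\end{equation}
Thus the second factor $\ell'$ of the level costs nothing here. This is what will allow us to iterate.

For a scale $\sigma$ define a weight $w=\prod w_v$ on $\A$ by
$$w_v=\one_{\vo_v}\ \ (v\notin S),\qquad w_v=\tfrac12(\one_{\vp_v^{-1}}+\one_{\vo_v})\ \ (v\in S_2),\qquad w_v=\one_{\sigma_v\Tr\vO_v}\ \ (v\in S_1\text{ finite}).$$
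At infinity put $w_v(y)=w_0(yL^{1/d}/\sigma_v)$, where $w_0\ge0$ is a fixed smooth function of compact support, equal to $1$ on a large ball. For both scales $w\approx1$ on the support of $b$, and
$$\int_\A w\approx X:=\frac D{D_1rL}.$$
We shall always have $X\ge1$. Let $\langle\cdot,\cdot\rangle_w$ be the inner product on functions on $F$ with weight $w$. By \eqref{bNorm}, the form \eqref{Bil} is
\begin{equation}\label{CS}
\preceq D\,\frac c{r^{1/2}}\,X^{-1/2}\,\big\|\Av_\ell\,a_\ell\lambda(1-\ell y)\big\|_w .
\end{equation}
For $\lambda=\lambda_\chi$, opening the square leads to the correlations
$$\Gamma(\ell_1,\ell_2)=\sum_{y\in F}w(y)\,\lambda_\chi(1-\ell_1y)\,\overline{\lambda_\chi(1-\ell_2y)}.$$
The divisor bound gives $\Gamma(\ell,\ell)\preceq X$.

\subsection{Bound of Infinite Dimensional Part}

\begin{proposition}\label{Corr}
Let $\chi$ be adapted, let $\ell_1\ne\ell_2$ lie in $\cL$, and put $n=\ell_2-\ell_1$. Then
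$$|\Gamma(\ell_1,\ell_2)-\Gamma_1|\preceq X\min\big(|n|_S^{-\kappa/2},\,c^{O(1)}L^{-\kappa/2}\big)\,\cV_\sigma(1,\ell_1\ell_2)^{1/2}\,\cV_\sigma(\chi^\natural,\ell_1\ell_2)^{1/2},$$
where $\Gamma_1=0$ if $\chi^\natural\ne1$. If $\chi=1$, then, with the convention $\lambda_{1,v}=1$ for $v\in S_1$,
$$\Gamma_1=V^2\prod_v\varsigma_v^2\int_{F_v}w_v(y)\lambda_{1,v}(1-\ell_1y)\lambda_{1,v}(1-\ell_2y)\,dy .$$
\end{proposition}

\begin{proof}
\emph{A second trace formula.} Let $Nz_i=\ell_i$, and write elements of $B'_v$ as $g=z_2\alpha_1-z_1\alpha_2j$. If $N\alpha_i=1-\ell_iy$, then
$$\det g=n,\qquad x(g)=-\ell_1(1-\ell_2y)/n.$$
The second formula is a bijection between $y$ and $x$.

For $v\notin S$ let $\phi'_v$ be the characteristic function of the image in $G_v$ of $\{\alpha_1,\alpha_2\in\vO_v,\ \det g\in n\vo_v^\times\}$. For $v\in S$ let $\phi'_v$ be supported on the image of $\{\det g=n\}$, and equal there to $\Phi_v(g)+\Phi_v(-g)$, where
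$$\Phi_v=\one_{\vR_v}\quad(v\in S_2),\qquad \Phi_v(g)=\chi_v(\alpha_1/\alpha_2)\,\varphi_v^\circ(\alpha_1)\varphi_v^\circ(\alpha_2)\,w_v\Big(\frac{1-N\alpha_1}{\ell_1}\Big)\quad(v\in S_1).$$
Here $|\sigma_v|_v\varphi_v^\circ$ is a smooth bump of width $\sigma_v$ at $1$, chosen so that $W_{\varphi_v^\circ}(1-\ell y)=1$ for all $\ell\in\cL$ and $y$ in the support of $w_v$.

We evaluate \eqref{Orb} in case (b). Up to the factor $|2|_v\chi_v(-z_1/z_2)$, it equals $w_v(y)$ for $v\in S_1$. At the other places it equals
$$w_v(y)\,\lambda_{\chi,v}(1-\ell_1y)\,\overline{\lambda_{\chi,v}(1-\ell_2y)}.$$
For $v\in S_2$ this is the computation of Lemma \ref{SmallOrb}. For $v\notin S$ it uses that $y$ is integral when both $1-\ell_iy$ are, as $\ell_1,\ell_2$ are coprime. There is no singular term, because $\alpha_1,\alpha_2$ are near $1$ at infinity.

So $\Gamma=I(\phi';1,\chi^\natural)$ up to a factor of modulus one, which is $1$ if $\chi=1$. Let $\Gamma_1$ be the part coming from $I_1$. If $\chi^\natural\neq1$, no character of the determinant has both periods non-zero, so $\Gamma_1=0$. If $\chi=1$, Lemma \ref{OneDim} and the product formula give the stated value.

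\emph{Reduction to an operator norm.} At finite $v$, the function $\phi_v'$ is invariant on each side under a group $\cK_v$ of level $\ell_1\ell_2$. For $v\mid\ell_1$ its support is $\cK_v$. For $v\mid\ell_2$ its support is $\cK_vj$, and $j^{-1}\cK_vj$ is the group attached to $\bar z_2$. The remaining cases are clear.

At infinity we apply \eqref{DMal} on both sides. This gives $\phi'=\sum h_i*\phi'_{ik}*h_k^*$. Since $|z_1|_v\asymp|z_2|_v$, the invariant vector fields have bounded coefficients in $\alpha_1,\alpha_2$. So the $\phi'_{ik}$ satisfy the same bounds on size and support as $\phi'$. By \eqref{VarNorm},
$$|\Gamma-\Gamma_1|\ll D\,\cV_\sigma(1,\ell_1\ell_2)^{1/2}\,\cV_\sigma(\chi^\natural,\ell_1\ell_2)^{1/2}\,\max_{i,k}\|\rR(\phi'_{ik})\|_{L^2_0}.$$

\emph{The operator norm.} The local $L^1$-norms are
$$\ll D_v^{-1}|\ell_1\ell_2/n|_v\int w_v .$$
For $v\in S_1$ this follows from Lemma \ref{OneDim} and $dx=|\ell_1\ell_2/n|_v\,dy$. Elsewhere it follows by counting cosets. The norms equal $1$ outside $S$ and $n\ell_1\ell_2$. By the product formula, the product of these bounds is $\approx X/D$. We improve on it using the fact that $L_0^2$ is $\theta$-tempered at every place.

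For $v\notin S$ with $v\mid n$, $\phi'_v$ is the Hecke operator of index $n$. Its norm on $L^2_0$ is $O(|n|_v^{-1/2-\theta-\epsilon})$, a gain of $|n|_v^{\kappa/2-\epsilon}$. These places together gain $|n|_S^{-\kappa/2+\epsilon}$, which proves the first bound.

For $v\in S_2$, $\phi'_v$ is the Hecke function times $1+\eta_v(\det g/n)$. Twisting preserves $\theta$-temperedness, so we gain $|n|_v^{\kappa/2-\epsilon}$ again. For $v\in S_1$, the Harish-Chandra function is $O(|n/\ell_1|_v^{1/2-\epsilon})$ on the support. The vectors involved may be taken $\cK_v$-invariant. At infinity, one more use of \eqref{DMal} gives them Sobolev norms $O(c_v^{O(1)})$. So the decay of matrix coefficients \cite[\S2.5.1]{MV} gains $c_v^{O(1)}|n/\ell_1|_v^{\kappa/2-\epsilon}$. All places together gain $c^{O(1)}(\Nr\ell_1)^{-\kappa/2+\epsilon}$, which proves the second bound.
\end{proof}

\subsection{Bound of One Dimensional Part}

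This subsection is needed only for part (2) of the theorem. We take $\chi=1$, $B=B'$, $\sigma=\rho$ and $\cL'=\cL$, where $\cL$ consists of $\approx L$ generators of prime ideals. Both trace formulas now have a main term. We remove them by Linnik's dispersion method, subtracting a truncated Ramanujan expansion from $\lambda_1$.

Put $\tilde\lambda_v=\varsigma_v\lambda_{1,v}$ for $v\notin S$, and $\tilde\lambda_v=\lambda_{1,v}=(1+\eta_v)\one_{\vp_v^{-1}}$ for $v\in S_2$. For $\xi\in\Xi$ define $\be_\xi=\prod_{v\notin S_1}\be_{\xi_v}$, where
$$\be_{\xi_v}(m)=D_v^{1/2}\one_{\vo_v}(m)\psi_v(\xi_vm)\qquad(\xi_v\ne0).$$
For $\xi_v=0$, let $\be_{\xi_v}$ be $1$ on $\vo_v$ and $\tilde\lambda_v$ outside $\vo_v$. Fourier expansion on $\vo_v$ gives
$$\tilde\lambda_v=\sum_{\xi_v}\gamma_v(\xi_v)\be_{\xi_v}.$$
The $\be_{\xi_v}$ are orthogonal for the measure $w_v(m)\,dm$, with squared norm $D_v$. So the functions $\be_\xi(-y)$ are orthogonal in $L^2(\A,w)$, with a common squared norm $X_0\approx X$. Define
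$$\Lambda=V\prod_{v\in S}\varsigma_v\preceq1,\qquad\lambda^\flat=\Lambda\sum_{H(\xi)\le L^{1/2}}\gamma(\xi)\be_\xi .$$

Let $H(\xi)\le L$, so that $\vq_\xi$ is prime to every $\ell\in\cL$. Since $\ell$ is everywhere a local norm, $\gamma(\ell\xi)=\gamma(\xi)$, and $\be_\xi(1-\ell y)=\psi(\xi)\be_{\ell\xi}(-y)$ on the support of $w$. Given $|a_\ell|\le1$, put
$$U(y)=\Av_\ell\,a_\ell\lambda_1(1-\ell y),\qquad M(y)=\Av_\ell\,a_\ell\lambda^\flat(1-\ell y)=\sum_{H(\xi)\le L^{1/2}}\mu(\xi)\be_\xi(-y),$$
where $\mu(\xi)=\Lambda\gamma(\xi)\Av_\ell\,a_\ell\psi(\xi/\ell)$. In terms of the Ramanujan sums $s_\vq(n)=\sum_{\vq_\xi=\vq}\psi(\xi n)$,
\begin{equation}\label{muId}
\sum_{\vq_\xi=\vq}|\mu(\xi)|^2=\frac{\Lambda^2}{\Nr\vq^2}\Av_{\ell_1,\ell_2}\,a_{\ell_1}\bar a_{\ell_2}s_\vq(\ell_2-\ell_1)=\frac{\Lambda^2}{\Nr\vq^2}\sum_{\vq_\xi=\vq}|\Av_\ell\,a_\ell\psi(\xi\ell)|^2.
\end{equation}
So Lemma \ref{Box}(3) gives, for $Z\le L$,
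\begin{equation}\label{mu}
\sum_{Z/2<H(\xi)\le Z}|\mu(\xi)|^2\preceq Z^{-2}+L^{-1},\qquad\text{hence}\qquad\sum_{H(\xi)\le L^{1/2}}|\mu(\xi)|\preceq1 .
\end{equation}

\begin{lemma}\label{Disp}
We have
$$\|U-M\|_w^2\preceq c^{O(1)}\big(XL^{-1}+D^{1/2}L^{1/4}+XL^{-\kappa/2}\,\Av_{\ell,\ell'}\cV_\rho(1,\ell\ell')\big).$$
\end{lemma}

\begin{proof}
We show that each of the three inner products equals $\Sigma=X_0\sum_{H(\xi)\le L^{1/2}}|\mu(\xi)|^2$, up to the stated error.

\emph{The term $\langle U,U\rangle_w$.} The diagonal contributes $\preceq X/L$. Off the diagonal we use Proposition \ref{Corr}. At $v\mid\ell$ we have $\tilde\lambda_v(1-\ell y)=1-1/q_v$. Parseval's formula at the other places gives
$$\Gamma_1=\Lambda^2X_0\big(1+O(1/L)\big)\sum_\vq s_\vq(n)\Nr\vq^{-2},$$
summed over $\vq$ prime to $S_1$ and $\ell_1\ell_2$. Since $|s_\vq(n)|\le\Nr(\vq+n\vo)$, restricting to $\Nr\vq\le L$ costs $\preceq X/L$. Adding the pairs $\ell_1=\ell_2$ to the truncated sum costs the same. By \eqref{muId} and \eqref{mu}, the result is $\Sigma$ with an error $\preceq X/L$.

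\emph{The term $\langle U,M\rangle_w$.} In $\sum_yw(y)\lambda_1(1-\ell y)\overline{\be_\xi(-y)}$ put $m=1-\ell y$. Detect $m\equiv1\bmod\ell$ by an average over $\zeta\in\ell^{-1}\vo/\vo$. If $v\in S_2$ and $\xi_v=0$, then $w_v\be_{\xi_v}=1$ on the support of $\lambda_{1,v}$. So the sum is an average over $\zeta$, with coefficients of modulus one, of the sums $\sum_mW_{\varphi^{\xi'}}(m)$ with $\xi'=\zeta-\xi/\ell$. Here $\varphi^{\xi'}$ is as in Lemma \ref{Voronoi} with $t=1$, up to a factor $c$. Its components in $S_1$ are $\varphi_v^\circ(\alpha)w_v((1-N\alpha)/\ell)$.

The terms $V\int\varphi^{\xi'}$ add up to $(1-1/\Nr\ell)X_0\Lambda\gamma(\xi)\psi(\xi/\ell)$. They contribute $\Sigma$ with an error $\preceq X/L$.

For the remainders let $H(\xi)\asymp Z\le L^{1/2}$. The triples $(\xi,\ell,\zeta)$ with $\zeta\ne0$ give distinct $\xi'$, with $H(\xi')\ll ZL$. Apply Lemma \ref{Voronoi} to these all together, and to the terms $\zeta=0$ for each $\ell$ separately. We get
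$$\sum_\xi\Av_\ell\Av_\zeta|\cD(\varphi^{\xi'})|^2\preceq c^{O(1)}DZ^2.$$
By Cauchy--Schwarz and \eqref{mu}, the remainders contribute $\preceq c^{O(1)}D^{1/2}$.

\emph{The term $\langle M,M\rangle_w$.} Apply Poisson summation to $w(y)(\be_\xi\overline{\be_{\xi'}})(-y)$. The zero frequencies give $\Sigma$. This function is a sum of $\preceq1$ products. Their factors at $v\in S_2$ are $\one_{\vp_v^{-1}}$, or $\eta_v(-y)\one_{|y|_v=q_v}$, or an additive character of $\vo_v$ times $q_v^{1/2}$ or $q_v$. The factor $q_v$ occurs only if $v$ divides both $\vq_\xi$ and $\vq_{\xi'}$.

Up to rapidly decaying tails, the Fourier transform of such a product is therefore $O(\mathsf h)$ on a translate of a box of volume $Y$, and zero outside it, where
$$\mathsf hY\preceq D^{1/2}L^{1/4},\qquad \mathsf h^2Y\preceq XL^{1/2}.$$
The translate lies in a box of volume at most $YH(\xi)H(\xi')\le YL$. So it contains a non-zero element of $F$ only if $1\preceq YL$. In that case $\mathsf h^2\preceq XL^{3/2}\le DL^{1/2}$. Hence the non-zero frequencies contribute $\preceq\mathsf h(1+Y)\preceq D^{1/2}L^{1/4}$. We conclude by \eqref{mu}.
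\end{proof}

\begin{lemma}\label{Model}
For $\lambda=\lambda^\flat$, the sum \eqref{Sum} equals $\Av_{\ell,\ell'}I_1(\phi_{\ell\ell'};1,1)$ with an error $\preceq DL^{-1/2}+c^{O(1)}D^{1/2}L^2$.
\end{lemma}

\begin{proof}
The sum over $x$ is $V\int\varphi+\cD(\varphi)$, where $\varphi(\beta)=\varphi_{\ell\ell'}(\beta)\lambda^\flat(1+N\beta)$. Put
$$I_0=\Lambda^2\frac D{D_1}\prod_{v\in S_1}\int W_{\varphi_{\ell\ell',v}}\preceq D.$$
We have $\int w_v\tilde\lambda_v\be_{\xi_v}=D_v\overline{\gamma_v(\xi_v)}$. Together with Lemma \ref{OneDim}, this gives
$$V\int\varphi=I_0\sum_{\Nr\vq\le L^{1/2}}\frac{s_\vq(1)}{\Nr\vq^2},\qquad I_1=I_0\big(1+O(1/L)\big)\sum_\vq\frac{s_\vq(1)}{\Nr\vq^2},$$
with $\vq$ prime to $S_1$. The difference is $\preceq DL^{-1/2}$.

In $\cD(\varphi)$ make the substitution leading to \eqref{Bil}, and then $\beta\mapsto z'\beta$, where $Nz'=\ell'$. The average of $\cD(\varphi)$ becomes a bounded combination of sums
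$$c^{O(1)}L^2\sum_{H(\xi)\le L^{1/2}}\mu(\xi)\,\cD(\varphi^{\ell'\xi}),$$
with $\varphi^{\ell'\xi}$ as in Lemma \ref{Voronoi} and $t=L^{-1/d}$. By that lemma and \eqref{mu}, the sum over $\xi$ is $\preceq c^{O(1)}D^{1/2}$.
\end{proof}

\subsection{Bound for Large Conductors}

\begin{proposition}\label{Large}
We have $\bL\preceq D^{1/2}c^{1/2}+D^{1/4}c^{3/4}$.
\end{proposition}

\begin{proof}
Use the functions of Lemma \ref{Norm} in $S_1$, and the idempotent of $K_v$ in $S_2$. In $S_2$ we have $O_v(x)\ll\one_{|x|_v\le D_v}$. Write $O_S=\prod_{v\in S}O_v$ and $\Theta(x)=D|x(1-x)|_S^{-1/2}$. Below, $x\neq0,1$ satisfies $|x|_v\ll D_v$ for $v\in S$.

For an ideal $\vn$ prime to $S$, let $\mathcal X_\vn$ be the set of such $x$ for which $\vn x$ is integral outside $S$. Since $\Theta(x)\le D/|x|_S+D/|1-x|_S$, Lemma \ref{Box}(2) gives the first of the bounds
\begin{equation}\label{Two}
\sum_{x\in\mathcal X_\vn}\Theta(x)\preceq D\Nr\vn,\qquad\sum_{x\in\mathcal X}\frac{|O_S(x)|^2}{\Theta(x)}\preceq c^2\,\mathsf m(\mathcal X).
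\end{equation}
The second follows from Lemmas \ref{Norm} and \ref{NormOrb}. In it, $\mathcal X$ is a union of sets $\mathcal X_\vn$, and $\mathsf m(\mathcal X)$ is the largest number of its points in a product over $v\in S$ of balls of radius $O(D_v/c_v)$, with $c_v=1$ in $S_2$.

First use the unit of the Hecke algebra outside $S$. Then $\mathsf m(\mathcal X_\vo)\preceq1+D/c$. By \eqref{Pos}, \eqref{RTF}, \eqref{Wald} and Cauchy--Schwarz,
$$D^{1/2}\bL\preceq D^{1/2}c+D^{1/2}c\,(1+D/c)^{1/2}.$$
This proves the proposition when $c\le Q^{8\epsilon}D$.

Otherwise put $Z=Q^{-\epsilon}(c/D)^{1/4}\geq Q^\epsilon$. We may assume that $Q$ is large. Let $t_\vn$ be the Hecke function, normalized to have modulus $\Nr\vn^{-1/2}$ on its support, and let $\lambda_\pi(\vn)$ be its eigenvalue. Outside $S$ use $\mathcal A*\mathcal A^*$, where $\mathcal A=\sum\overline{\lambda_\pi(\vl)}\,t_\vl$ is summed over the primes $\vl\notin S$ with $Z<\Nr\vl\le2Z$. By the prime number theorem for $\pi\times\tilde\pi$, we have $\sum|\lambda_\pi(\vl)|^2\approx Z$. The Hecke relations give
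$$\mathcal A*\mathcal A^*=\sum_{\Nr\vn\le4Z^2}y_\vn t_\vn,\qquad\sum|y_\vn|^2\preceq Z^2.$$

Hence $I_{\rm sing}\preceq D^{1/2}cZ$. The orbital integral outside $S$ is
$$\preceq a(x):=\sum_\vn|y_\vn|\Nr\vn^{-1/2}\one_{\mathcal X_\vn}(x).$$
By \eqref{Two},
$$\sum_xa(x)^2\Theta(x)\preceq D\sum_{\vn,\vn'}|y_\vn y_{\vn'}|\frac{\Nr(\vn+\vn')}{\Nr(\vn\vn')^{1/2}}\preceq DZ^2 .$$
Two distinct points of $\mathcal X=\bigcup\mathcal X_\vn$ satisfy $|x-x'|_S\ge(2Z)^{-4}\gg Q^{4\epsilon}D/c$. So $\mathsf m(\mathcal X)\le1$. We obtain $D^{1/2}Z^2\bL\preceq D^{1/2}cZ$, that is, $\bL\preceq D^{1/4}c^{3/4}$.
\end{proof}

\subsection{Finalizing the Proof}

\begin{proof}[Proof of Theorem \ref{Main}(1)]
We must show $\bL\preceq D^{1/2-\kappa/16}c^{3/4}$. For $c\ge D^{1/4}$ this follows from Proposition \ref{Large}. For $Q^{-\epsilon}D^{1/10}\le c\le D^{1/4}$ it follows from Lemma \ref{Reduction}(3).

In the remaining range put $L=(D/c^{10})^{1/4}\ge Q^\epsilon$. Let $\cL$ consist of the squares $u^2$, where $u$ runs over generators, balanced at infinity, of the principal primes outside $S$ with norm in $(L^{1/2},2L^{1/2}]$. Then $|\cL|\approx L^{1/2}$. Take $\cL'=\{1\}$, and take the scale $\sigma=\rho^2/2$ for the weight $w$, so that $r=c^2$.

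Since $D_1r^2L^2\ll c^5L^2=D^{1/2}$, both variances in Proposition \ref{Corr} are $\preceq1$ by Lemma \ref{Reduction}(2). Lemma \ref{Box}(2), applied to $u_1-u_2$ and $u_1+u_2$, gives
$$\Av_{u_1\ne u_2}|u_1^2-u_2^2|_S^{-\kappa/2}\preceq L^{-\kappa/2}.$$
As $\Omega^\natural\ne1$, there is no main term. Therefore
$$\|\Av_\ell\,a_\ell\lambda_\Omega(1-\ell y)\|_w^2\preceq X(L^{-1/2}+L^{-\kappa/2}).$$
By Lemma \ref{SmallOrb} and \eqref{CS},
$$\Av_\ell\cV_\rho(\Omega,\ell)\preceq c^3LD^{-1/2}+L^{-\kappa/4}\ll L^{-\kappa/4}.$$
Lemma \ref{Reduction}(1) now gives $\bL\preceq D^{1/2-\kappa/16}c^{5\kappa/8}$, which suffices.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}(2)]
By part (1) we may assume that $D$ is large and $c\le D^{1/10}$. Put
$$L=D^{1/(4+\kappa)},\qquad\Delta=L^{-\kappa/2}=L^2D^{-1/2}=D^{-\frac{1-2\theta}{10-4\theta}}.$$
Take $\sigma=\rho$, and let $\cL=\cL'$ be the set given by Lemma \ref{Abund} below. For adapted $\chi$ put $\sV(\chi)=\Av_{\ell,\ell'}\cV_\rho(\chi,\ell\ell')$. We claim that for some $A_0$ depending only on $F$,
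\begin{equation}\label{Rec}
\sV(\chi)\preceq c^{A_0}\big(\Delta+\Delta^{1/2}\,\sV(1)^{1/4}\,\sV(\chi^\natural)^{1/4}\big)\qquad\text{if }\chi^\natural\ne1\text{ or }\chi=1.
\end{equation}

In both cases the singular term contributes $\preceq c^3\Delta$. If $\chi^\natural\neq1$, then $I_1=0$. Proposition \ref{Corr} and Cauchy--Schwarz give
$$\|\Av_\ell\,a_\ell\lambda_\chi(1-\ell y)\|_w^2\preceq X\big(L^{-1}+c^{O(1)}\Delta\,\sV(1)^{1/2}\sV(\chi^\natural)^{1/2}\big),$$
and we apply \eqref{CS}. If $\chi=1$, write $\lambda_1=\lambda^\flat+(\lambda_1-\lambda^\flat)$ in \eqref{Sum}. By Lemma \ref{Model}, the first part cancels $I_1$ up to $c^{O(1)}D\Delta$. To the second part we apply \eqref{CS} and Lemma \ref{Disp}, noting that $L^{-1}$ and $L^{5/4}D^{-1/2}$ are at most $\Delta^2$. This proves \eqref{Rec}.

For $\chi=1$, \eqref{Rec} gives $\sV(1)\preceq c^{2A_0}\Delta$. Now put
$$\chi_0=\Omega,\qquad\chi_{k+1}=\chi_k^\natural,\qquad u_k=1+\frac{\sV(\chi_k)}{c^{2A_0}\Delta}.$$
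If $\chi_{k+1}\ne1$, as is the case for $k=0$, then \eqref{Rec} gives $u_k\preceq u_{k+1}^{1/4}$.

Suppose instead that $\chi_{k+1}=1$, with $k\ge1$. As $\chi_k$ is trivial on $\A^\times$, it equals $\tau\circ N$ with $\tau^2=1$ and $\tau$ unramified outside $S$. Multiplication by $\tau\circ\det$ is an isometry of $L_0^2$, and $\tau\circ\det=1$ on the support of the $h_i$. So $\sV(\chi_k)=\sV(1)$ and $u_k\preceq1$.

Finally, $u_k\ll Q^{O(1)}$ by Lemma \ref{Reduction}(2), with an exponent independent of $k$. Hence $u_0\preceq Q^{O(4^{-k})}$ for every fixed $k$, that is, $u_0\preceq1$. Lemma \ref{Reduction}(1) gives $\bL\preceq c^{2A_0}D^{1/2}\Delta$.
\end{proof}

\section{Abundance of Split Places}\label{Split}

\begin{lemma}\label{Abund}
Suppose that $F$ has property \textup{(ZF)}, that $Q$ is large and that $Q^{1/10}\le L\le Q$. Then there are $\approx L$ prime ideals of norm in $(L,2L]$ generated by an auxiliary level $\ell$ with $|\ell|_v\asymp|L^{1/d}|_v$ for all $v\mid\infty$.
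\end{lemma}

\begin{proof}
Let $\mathcal G$ be the quotient of $F^\times\backslash\A^\times$ by the image of
$$\prod_{v\mid\infty}F_v^{\times2}\prod_{v\in S,\ v\nmid\infty}\vo_v^{\times2}\prod_{v\notin S}\vo_v^\times .$$
It has order $O(1)^{|S|}\preceq1$, and its characters $\tau$ have conductor $O(Q)$. We may take $\sigma_0>1/2$ in (ZF). The explicit formula \cite[Chapter 5]{IK} then gives
$$\sum_{L<\Nr\vl\le2L}\tau(\vl)\log\Nr\vl=\one_{\tau=1}L+O\big(L^{\sigma_0}\log^2Q\big).$$
By orthogonality, $\approx L$ of these primes lie outside $S$ and have trivial class in $\mathcal G$.

Such a prime has a generator $\ell$ that is a square in $F_v$ for every $v\in S$. By the reciprocity law for $\eta$ the prime splits in $E$. So $\ell$ is a local norm at every place, and it is an auxiliary level. Multiplying $\ell$ by the square of a unit gives the condition at infinity.
\end{proof}

\end{document}
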